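\documentclass[preprint,1p]{elsarticle}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}
\newdefinition{remark}{Remark}
\newproof{proof}{Proof}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\vv}{\mathbf{v}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\begin{frontmatter}

\title{Effective potentials and nonexistence of fully localized gravity water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the irrotational gravity water wave problem has no fully localized solitary wave of finite kinetic energy in dimension three or higher, in finite or infinite depth. This removes the sign condition from a theorem of Craig. We need no rate of decay, no smallness and no restriction on the speed, and the surface may overhang or have corners. Following Arkoudis and Smyrnelis, we regard the wave as a map from the transverse variables into a space of planar configurations equipped with an effective potential. The Pohozaev identity of this reduced problem turns out to be incompatible with the dilations of the planar configurations. The same method excludes fully localized internal waves, both in fluids with any number of layers and in continuously stratified flows without stagnation.
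\end{abstract}

\end{frontmatter}

\section{Introduction}

This paper has two parts. In the first one, we derive Hamiltonian and Pohozaev identities for a class of steady conservation laws. We follow the reduction by which Arkoudis and Smyrnelis \cite{AS} carried the ground state problem of Berestycki and Lions \cite{BL} over to maps with values in a function space. In the second one, we use these identities to decide whether a gravity water wave of permanent form can be localized in all horizontal directions. For general background on steady water waves we refer to the survey \cite{survey}.

We write $X=(x,y)\in\R\times\R^d$ for the horizontal variables and $z$ for the vertical one. The wave travels with speed $c\in\R$ along the unit vector $\ee$ of the $x$ axis. Thus $d=0$ is the planar problem and $d=1$ is the physical one. Given the depth $h\in(0,\infty]$ and the gravity $g>0$, the unknowns are a connected open set $\Omega\subset\{z>-h\}$, with outer normal $\nu$ and free surface $\Gamma=\partial\Omega\cap\{z>-h\}$, and a velocity potential $\phi:\Omega\to\R$. They satisfy
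\begin{subequations}\label{ww}
\begin{equation}\label{ww1}
\Delta\phi=0\ \text{ in }\Omega,\qquad (\nabla\phi-c\ee)\cdot\nu=0\ \text{ on }\partial\Omega,
\end{equation}
\begin{equation}\label{ww2}
\tfrac12|\nabla\phi|^2-c\phi_x+gz=0\ \text{ on }\Gamma .
\end{equation}
\end{subequations}
We call the wave \emph{fully localized} if $\Gamma$ lies between two horizontal planes and if, for some $R_0>0$ and some continuous function $\eta$,
\begin{subequations}\label{loc}
\begin{equation}\label{loc1}
\Omega\cap\{|X|>R_0\}=\{|X|>R_0,\ -h<z<\eta(X)\},\qquad \lim_{|X|\to\infty}\eta(X)=0,
\end{equation}
\begin{equation}\label{loc2}
\int_\Omega|\nabla\phi|^2<\infty .
\end{equation}
\end{subequations}

When $d=0$ the situation is well understood. Solitary waves exist in finite depth \cite{FH,AT}. They do not exist in infinite depth, as shown by Hur \cite{Hur} under a decay assumption and by Ifrim and Tataru \cite{IT} without it. When $d=1$, fully localized waves exist if surface tension is added to \eqref{ww2}, cf. \cite{GS,BGSW,BGW1,BGW2}. For pure gravity waves and $d\geq1$, Craig \cite{Craig} proved that there is no solitary wave of elevation. In deep water, Wheeler \cite{Wheeler} excluded waves of pure elevation or pure depression with algebraic decay. These results leave aside profiles that change sign, although such profiles are the natural candidates: the lump of the KP-I equation changes sign, and so do the capillary-gravity waves just mentioned. To the best of our knowledge, the problem without a sign condition has remained open.

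We prove in Corollary \ref{cor:surface} that for every $d\geq1$, $h\in(0,\infty]$ and $c\in\R$, \emph{the state of rest is the only solution of \eqref{ww}--\eqref{loc}}. This is a particular case of Theorem \ref{th:layers}, which concerns weak solutions in a fluid made of any number of homogeneous layers. Theorem \ref{th:strat} gives the same conclusion for continuously stratified flows without stagnation, where the velocity is not assumed to be irrotational.

Let us describe the method, assuming for the moment that $\Gamma$ is a graph and that everything decays fast. In \cite{AS}, a solution of an elliptic system in $\R^{d+k}$ is viewed as a map from $\R^d$ into a space of functions of the other $k$ variables, and the energy of a slice becomes an effective potential on that space. Here we view the wave as the map
$$\R^d\ni y\mapsto U(y)=\big(\eta(\cdot,y),\phi(\cdot,y,\cdot)\big),$$
whose values are planar configurations. Let $\xi$ be the trace of $\phi$ on $\Gamma$, and set
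\begin{equation}\label{defW}
\mathcal W(U)=\int_\R\Big(\int_{-h}^{\eta}\tfrac12(\phi_x^2+\phi_z^2)\,dz+\tfrac g2\eta^2-c\,\eta\,\xi_x\Big)dx,\qquad
\|\nabla U\|^2=\int_\R\int_{-h}^\eta|\nabla_y\phi|^2\,dz\,dx .
\end{equation}
The solutions of \eqref{ww} are the critical points of $\int_{\R^d}\big(\frac12\|\nabla U\|^2+\mathcal W(U)\big)dy$. A fully localized wave is therefore a solution of ground state type, converging to the state of rest as $|y|\to\infty$. As in \cite[Appendix A]{AS}, it satisfies the Pohozaev identity
\begin{equation}\label{poh0}
\Big(1-\frac d2\Big)\int_{\R^d}\|\nabla U\|^2\,dy=d\int_{\R^d}\mathcal W(U)\,dy .
\end{equation}
On the other hand, the space of planar configurations has two dilations of its own, namely $x\mapsto\lambda x$ and $\phi\mapsto\lambda\phi$. Stationarity under both of them gives
\begin{equation}\label{fib0}
\int_{\R^d}\mathcal W(U)\,dy=-\int_\Omega\Big(\phi_z^2+\frac32|\nabla_y\phi|^2\Big).
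\end{equation}
The effective potential is thus too negative for \eqref{poh0} to hold, unless $\phi_z$ and $\nabla_y\phi$ vanish. In contrast with \cite{AS}, where the reduction produces solutions, here it produces an obstruction.

The main difficulty is to justify this under assumption \eqref{loc} alone. The momentum density is linear in $\nabla\phi$, and need not be integrable. The energy does not control the product $\eta\,\nabla\xi$, and we have no information on the slope of $\Gamma$. We get around this by deriving the transverse identity slice by slice, before integrating in $y$. Then only the $x$ component of the momentum survives, and the kinematic condition expresses it through integrable densities (cf. Lemma \ref{lem:impulse}). The finiteness of the potential energy is obtained along the way.

Several ingredients have a long history. For planar waves, the two identities behind \eqref{fib0} go back to Starr \cite{Starr} and Longuet-Higgins \cite{LH}; see also the conservation laws of Benjamin and Olver \cite{BO}. Hamiltonian identities on slices were introduced for elliptic systems by Gui \cite{Gui}. Pohozaev identities in separate directions were combined by de Bouard and Saut \cite{dBS} to exclude localized waves of the KP-II equation, which is the long wave model for our problem. Related arguments apply to supersonic waves of Schr\"odinger equations \cite{Maris1} and to the Euler--Poisson system \cite{BK}. The transverse dilation is also central in the existence theory for the Gross--Pitaevskii equation \cite{Maris2,BR}.

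Finally, we point out that with surface tension our method gives an exact identity instead of a contradiction (cf. Proposition \ref{prop:cap}). It does not decide whether pure capillary waves can be fully localized, nor whether a gravity wave can be a localized perturbation of a planar solitary wave.

\section{Identities for the effective potential}\label{sec:abstract}

In this section we work with functions of $X=(x,y)\in\R^{1+d}$, where $d\geq1$. In the applications they are integrals over the depth. We write $\partial_0=\partial_x$, and $\partial_j=\partial_{y_j}$ for $1\leq j\leq d$. Integrals without a domain are taken over $\R^{1+d}$. Throughout the paper, $\chi$ is a fixed smooth even function, nonincreasing on $[0,\infty)$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

\subsection{The direction of propagation}

Let $c\in\R$. We consider functions $S_{ij}$, $M_i$ ($0\leq i,j\leq d$) and $F$, satisfying the following assumptions:
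\begin{itemize}
\item[(\textbf{H1})] $S_{ij}\in L^1$, $M_i\in L^2$, and $F=F_0+V$, where $F_0\in L^1$, and $V\geq0$ is a bounded measurable function tending to $0$ at infinity.
\item[(\textbf{H2})] For every $i=0,\dots,d$ and every $f\in C_c^\infty(\R^{1+d})$,
\begin{equation}\label{mom}
\int\Big(\sum_{j=0}^dS_{ij}\,\partial_jf+(cM_0-F)\,\partial_if-cM_i\,\partial_xf\Big)=0 .
\end{equation}
\end{itemize}
That is, $M$ is a momentum, $S$ is its flux, and $cM_0-F$ is a pressure. The function $F$ will be the energy density.

\begin{lemma}\label{lem:long}
Under assumptions (\textbf{H1})--(\textbf{H2}), we have $V\in L^1$ and $\int F=\int S_{00}$.
\end{lemma}
\begin{proof}
When $i=0$, the terms containing $M_0$ cancel in \eqref{mom}. Given $L>0$, let $a(x)=\int_0^x\chi(t/L)\,dt$ and $b(y)=\chi(|y|/L)$. We take $f=a(x)\chi(x/R)b(y)$, and let $R\to\infty$. The terms containing $\chi'(x/R)/R$ tend to $0$, because $S_{00}$ and $F_0$ are integrable and $V$ tends to $0$ at infinity. Hence
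$$\int(F-S_{00})\,\chi(x/L)\,\chi(|y|/L)=\sum_{j=1}^d\int S_{0j}\,a\,\partial_jb .$$
Since $|a|\leq2L$, the functions $a\,\partial_jb$ are bounded uniformly in $L$, and they vanish for $|y|\leq L$. Thus the right hand side tends to $0$ as $L\to\infty$. We conclude by monotone convergence for $V$, and by dominated convergence for $F_0-S_{00}$. \qed
\end{proof}

\subsection{The transverse directions}

To define the effective potential, we have to integrate $cM_0$ with respect to $x$. This is made possible by a further assumption:
\begin{itemize}
\item[(\textbf{H3})] In the sense of distributions,
\begin{equation}\label{imp}
cM_0=q+\sum_{k=0}^d\partial_kJ_k+\partial_x(\Psi_1+\Psi_2),
\end{equation}
where $q,J_k\in L^1$, $\Psi_1\in L^2$, and $\Psi_2\in H^1_{loc}$ with $\nabla\Psi_2\in L^2$.
\end{itemize}
For $f\in L^1(\R^{1+d})$ we set $\overline f(y)=\int_\R f(x,y)\,dx$. Discarding the $x$ derivatives in \eqref{imp}, we are led to the following distribution on $\R^d$, which plays the role of $y\mapsto\mathcal W(U(y))$ in \eqref{defW}:
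\begin{equation}\label{effpot}
\mathcal W=\overline F-\frac12\sum_{k=1}^d\overline{S_{kk}}-\overline q-\sum_{k=1}^d\partial_k\overline{J_k}.
\end{equation}
Its integral is defined by
\begin{equation}\label{intW}
\int_{\R^d}\mathcal W:=\lim_{L\to\infty}\big\langle\mathcal W,\chi(|\cdot|/L)\big\rangle=\int\Big(F-\frac12\sum_{k=1}^dS_{kk}-q\Big).
\end{equation}

\begin{theorem}\label{th:poh}
Under assumptions (\textbf{H1})--(\textbf{H3}), the following identities hold.
\begin{itemize}
\item[(i)] $\sum_{k=1}^d\partial_k\overline{S_{jk}}=\partial_j\big(\frac12\sum_{k=1}^d\overline{S_{kk}}+\mathcal W\big)$ in $\mathcal D'(\R^d)$, for $j=1,\dots,d$.
\item[(ii)] $\int S_{jj}=\int(F-q)$, for $j=1,\dots,d$. In particular,
\begin{equation}\label{poh}
\Big(1-\frac d2\Big)\sum_{k=1}^d\int S_{kk}=d\int_{\R^d}\mathcal W .
\end{equation}
\end{itemize}
\end{theorem}
\begin{proof}
Fix $j\in\{1,\dots,d\}$ and $b\in C_c^\infty(\R^d)$, and let $f=\chi(x/R)b(y)$. In view of \eqref{imp}, and since $\int\partial_x\Psi_2\,\partial_jf=\int\partial_j\Psi_2\,\partial_xf$, we have
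$$\int cM_0\,\partial_jf=\int\Big(q\,\partial_jf-\sum_{k=0}^dJ_k\,\partial_k\partial_jf-\Psi_1\,\partial_x\partial_jf+\partial_j\Psi_2\,\partial_xf\Big).$$
We substitute this in \eqref{mom} with $i=j$, and let $R\to\infty$. The functions $\partial_xf$ and $\partial_x\partial_jf$ are $O(R^{-1})$ in $L^\infty$ and $O(R^{-1/2})$ in $L^2$. They are multiplied by $S_{j0},J_0\in L^1$ and by $M_j,\Psi_1,\partial_j\Psi_2\in L^2$, so that the corresponding terms disappear. All the other coefficients are integrable, by Lemma \ref{lem:long}. We obtain
\begin{equation}\label{slice}
\int_{\R^d}\Big(\sum_{k=1}^d\overline{S_{jk}}\,\partial_kb+(\overline q-\overline F)\,\partial_jb-\sum_{k=1}^d\overline{J_k}\,\partial_k\partial_jb\Big)dy=0,
\end{equation}
which is (i).

Next, we take $b=y_j\chi(|y|/L)$ in \eqref{slice}. As $L\to\infty$, the functions $\partial_kb$ remain bounded and converge pointwise to $\delta_{jk}$, while $\|D^2b\|_{L^\infty}=O(1/L)$. This gives $\int S_{jj}=\int(F-q)$. Summing over $j$ and using \eqref{intW}, we get \eqref{poh}. \qed
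\end{proof}

\begin{corollary}\label{cor:rigid}
Assume (\textbf{H1})--(\textbf{H3}). Assume also that $S_{11},\dots,S_{dd}\geq0$, and that for some nonnegative $G\in L^1$,
\begin{equation}\label{qK}
\int q=\int\Big(\sum_{i=0}^dS_{ii}+G\Big).
\end{equation}
Then $S_{11}=\dots=S_{dd}=G=0$ almost everywhere.
\end{corollary}
\begin{proof}
Let $\Sigma=\sum_{k=1}^d\int S_{kk}$. Lemma \ref{lem:long}, \eqref{intW} and \eqref{qK} give $\int_{\R^d}\mathcal W=-\int G-\frac32\Sigma$, whereas \eqref{poh} reads $\int_{\R^d}\mathcal W=(\frac1d-\frac12)\Sigma$. Hence $(1+\frac1d)\Sigma+\int G=0$. \qed
\end{proof}

\section{Nonexistence of fully localized waves}\label{sec:waves}

\subsection{Surface waves and interfacial waves}

We consider $N\geq2$ fluids of densities $\rho_1>\dots>\rho_N\geq0$, filling the region $D=\R^{1+d}\times(h_0,h_N)$. At rest, the $k$-th fluid occupies the layer $h_{k-1}<z<h_k$, where
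$$-\infty\leq h_0<h_1<\dots<h_N\leq+\infty .$$
The case $\rho_N=0$ corresponds to a free surface. We fix constants $B_k$ such that the hydrostatic pressure, given by $p_0(z)=B_k-\rho_kgz$ for $h_{k-1}<z<h_k$, extends continuously to $(h_0,h_N)$. Since $p_0$ is convex, the function
$$\gamma_k(z)=p_0(z)-B_k+\rho_kgz$$
is nonnegative. It vanishes only when $h_{k-1}\leq z\leq h_k$.

A wave consists of disjoint open sets $\Omega_1,\dots,\Omega_N$, covering $D$ up to a negligible set, and of potentials $\phi_k:\Omega_k\to\R$. If $\rho_N=0$ we set $\phi_N=0$. The pressure is defined by
\begin{equation}\label{press}
p=B_k-\rho_k\big(\tfrac12|\nabla\phi_k|^2-c\,\partial_x\phi_k+gz\big)\quad\text{in }\Omega_k .
\end{equation}
We make the following assumptions.
\begin{itemize}
\item[(\textbf{A1})] For $|X|>R_0$, the set $\Omega_k$ is given by $\eta_{k-1}(X)<z<\eta_k(X)$. Here $\eta_0=h_0$, $\eta_N=h_N$, and for $0<k<N$ the function $\eta_k$ is continuous and tends to $h_k$ at infinity. Moreover, there is a number $Z$, larger than $|h_k|+1$ for every finite $h_k$, such that $D\cap\{z<1-Z\}\subset\Omega_1$ and $D\cap\{z>Z-1\}\subset\Omega_N$.
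\item[(\textbf{A2})] If $\rho_k>0$, then $\Omega_k$ is connected, $\phi_k$ is square integrable on bounded subsets of $\Omega_k$, and $\nabla\phi_k\in L^2(\Omega_k)$.
\item[(\textbf{A3})] If $\rho_k>0$, then $\int_{\Omega_k}(\nabla\phi_k-c\ee)\cdot\nabla\psi=0$ for every $\psi\in H^1(\Omega_k)$ with bounded support.
\item[(\textbf{A4})] For every $i=0,\dots,d$ and every $\psi\in C_c^\infty(\R^{2+d})$,
$$\sum_{k=1}^N\int_{\Omega_k}\Big(\rho_k\,\partial_i\phi_k\,(\nabla\phi_k-c\ee)\cdot\nabla\psi+p\,\partial_i\psi\Big)=0 .$$
\end{itemize}
Assumption (\textbf{A3}) is the weak form of \eqref{ww1}. It implies that $\phi_k$ is harmonic. Assumption (\textbf{A4}) is the horizontal part of the Euler equations in the sense of distributions, and it encodes the continuity of the pressure across the interfaces.\footnote{A similar formulation, by domain variations, is used for planar waves in \cite{VW}.} No smoothness of the interfaces is required, and their shape is arbitrary in a bounded region.

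\begin{theorem}\label{th:layers}
Let $d\geq1$, $c\in\R$ and $g>0$. Under assumptions (\textbf{A1})--(\textbf{A4}), we have $\nabla\phi_k\equiv0$, and $\Omega_k=\R^{1+d}\times(h_{k-1},h_k)$ up to a negligible set, for every $k$.
\end{theorem}
\begin{proof}
Let $\Omega_k(X)=\{z:(X,z)\in\Omega_k\}$ and $\Omega_k'(X)=\Omega_k(X)\cap(-Z,Z)$. We introduce the functions
\begin{align*}
S_{ij}&=\sum_k\rho_k\int_{\Omega_k(X)}\partial_i\phi_k\,\partial_j\phi_k\,dz,&
G&=\sum_k\rho_k\int_{\Omega_k(X)}(\partial_z\phi_k)^2\,dz,\\
M_i&=\sum_k\rho_k\int_{\Omega_k'(X)}\partial_i\phi_k\,dz,&
V&=\sum_k\int_{\Omega_k(X)}\gamma_k(z)\,dz,
\end{align*}
as well as $K=\sum_{i=0}^dS_{ii}+G$ and $F=\frac12K+V$. In the next two lemmas we check the assumptions of Corollary \ref{cor:rigid}.

\begin{lemma}\label{lem:mom}
Assumptions (\textbf{H1}) and (\textbf{H2}) hold. Moreover, $\eta_k-h_k$ is square integrable near infinity, for $0<k<N$.
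\end{lemma}
\begin{proof}
By (\textbf{A2}), the functions $S_{ij}$ and $G$ are integrable. The sets $\Omega_k'(X)$ have length at most $2Z$, so that $M_i\in L^2$. The function $V$ is bounded, because $\gamma_k$ vanishes on $\Omega_k\cap\{|z|\geq Z\}$. For large $|X|$ we compute
\begin{equation}\label{Vfar}
V=\frac g2\sum_{k=1}^{N-1}(\rho_k-\rho_{k+1})(\eta_k-h_k)^2 .
\end{equation}
Thus $V$ tends to $0$ at infinity, and (\textbf{H1}) holds with $F_0=\frac12K$.

Given $f\in C_c^\infty(\R^{1+d})$ and $\Lambda>Z$, we take $\psi=f(X)\chi(z/\Lambda)$ in (\textbf{A4}), and we write \eqref{press} as
$$p=p_0-\gamma_k-\tfrac12\rho_k|\nabla\phi_k|^2+c\rho_k\,\partial_x\phi_k .$$
The integral of $p_0\,\partial_i\psi$ over $D$ vanishes. The terms which are linear in $\phi_k$ add up to
$$c\rho_k\,\chi(z/\Lambda)\big(\partial_x\phi_k\,\partial_if-\partial_i\phi_k\,\partial_xf\big).$$
A horizontal plane of $D$ at height $|z|\geq Z$ is contained in a single fluid, and the integral of this Jacobian over such a plane is zero. Hence the linear terms contribute exactly $c\int(M_0\,\partial_if-M_i\,\partial_xf)$. The term containing $\chi'(z/\Lambda)$ is quadratic in $\nabla\phi_k$, and it is $O(1/\Lambda)$. Letting $\Lambda\to\infty$, we obtain \eqref{mom}. The last assertion follows from Lemma \ref{lem:long} and \eqref{Vfar}. \qed
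\end{proof}

\begin{lemma}\label{lem:impulse}
Assumption (\textbf{H3}) holds, with $\int q=\int K$.
\end{lemma}
\begin{proof}
We fix a fluid with $\rho_k>0$, and drop the index $k$ from $\Omega_k$, $\Omega_k'$ and $\phi_k$. It suffices to decompose $cm$ as in \eqref{imp}, where $m(X)=\int_{\Omega'(X)}\phi_x\,dz$, with a function $q$ whose integral is $\int_\Omega|\nabla\phi|^2$. The lemma then follows by summation. We write the length of $\Omega'(X)$ as $\ell_\infty+\ell(X)$, where $\ell_\infty$ is the length of $(h_{k-1},h_k)\cap(-Z,Z)$. The function $\ell$ is bounded, and $\ell\in L^2$ by Lemma \ref{lem:mom}.

We first construct a smooth function $\varphi$ on $\R^{1+d}$, and a reference potential $\tilde\phi$ on $\Omega$. Since $N\geq2$, at most one of $h_{k-1}$ and $h_k$ is infinite.
\begin{itemize}
\item If both are finite, we choose $z_*\in(h_{k-1},h_k)$, and a smooth function $\varphi$ equal to $\phi(\cdot,z_*)$ for large $|X|$. We set $\tilde\phi(X,z)=\varphi(X)$.
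\item If $h_{k-1}=-\infty$, we take $z_*=-Z$ and $\varphi=\phi(\cdot,z_*)$. We set $\tilde\phi=\phi$ for $z\leq z_*$, and $\tilde\phi(X,z)=\varphi(X)$ for $z>z_*$.
\item If $h_k=+\infty$, we proceed symmetrically with $z_*=Z$.
\end{itemize}
For large $|X|$, the set $\Omega$ contains a ball of fixed radius centered at $(X,z_*)$. The mean value inequality for the harmonic field $\nabla\phi$ then shows that $\nabla\varphi\in L^2(\R^{1+d})$. Consequently, $\nabla\tilde\phi\in L^2(\Omega)$.

Let $\omega=\phi-\tilde\phi$. It vanishes for $|z|\geq Z$. For large $|X|$, the set $\Omega'(X)$ is an interval whose closure contains $z_*$, and $\omega(X,z_*)=0$. Therefore
$$\int_{\Omega'(X)}\omega^2\,dz\leq4Z^2\int_{\Omega'(X)}\phi_z^2\,dz .$$
Together with (\textbf{A2}), this proves that $\omega\in H^1(\Omega)$. We may thus take $\psi=f\omega$ in (\textbf{A3}), for any $f\in C_c^\infty(\R^{1+d})$:
$$\int_\Omega\big(f\,\nabla\phi\cdot\nabla\omega+\omega\,\nabla_X\phi\cdot\nabla f-cf\omega_x-c\,\omega f_x\big)=0 .$$
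Since $\int_{\Omega(X)}\omega_x\,dz=m-(\ell_\infty+\ell)\varphi_x$, this means that $cm$ has the form \eqref{imp}, with
\begin{align*}
q&=\int_{\Omega(X)}\nabla\phi\cdot\nabla\omega\,dz+c\,\ell\,\varphi_x,& J&=-\int_{\Omega(X)}\omega\,\nabla_X\phi\,dz,\\
\Psi_1&=c\int_{\Omega(X)}\omega\,dz,& \Psi_2&=c\,\ell_\infty\varphi .
\end{align*}
By the Cauchy--Schwarz inequality, $q,J\in L^1$ and $\Psi_1\in L^2$.

It remains to compute $\int q$. By Lemma \ref{lem:approx}, there are functions $\psi_R\in H^1(\Omega)$ with bounded support, and functions $\varphi_R\in C^1_c(\R^{1+d})$, such that $\psi_R(X,z)=\varphi_R(X)$ for $|z|<Z$, and
$$\nabla\psi_R\to\nabla\tilde\phi\ \text{ in }L^2(\Omega),\qquad\nabla\varphi_R\to\nabla\varphi\ \text{ in }L^2(\R^{1+d}).$$
Indeed, we use part (i) of that lemma in the first case above. In the other two cases, we use part (ii) in the half-space bounded by $z=z_*$, and extend the approximations independently of $z$. The set $\Omega\cap\{|z|\geq Z\}$ is empty or a half-space, so the integral of $\partial_x\psi_R$ over it is zero. Hence (\textbf{A3}) gives
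$$\int_\Omega\nabla\phi\cdot\nabla\psi_R=c\int(\ell_\infty+\ell)\,\partial_x\varphi_R=c\int\ell\,\partial_x\varphi_R .$$
In the limit, $\int_\Omega\nabla\phi\cdot\nabla\tilde\phi=c\int\ell\,\varphi_x$. We conclude that
$$\int q=\int_\Omega\nabla\phi\cdot\nabla(\omega+\tilde\phi)=\int_\Omega|\nabla\phi|^2 .$$
\qed
\end{proof}

We can now complete the proof of Theorem \ref{th:layers}. By Corollary \ref{cor:rigid}, we have $\partial_z\phi_k=0$ and $\nabla_y\phi_k=0$. If $\rho_k>0$, then $\phi_k$ is harmonic and $\Omega_k$ is connected, so that $\nabla\phi_k$ is constant. This constant is zero, since $\Omega_k$ has infinite measure. Lemma \ref{lem:long} now yields $\int V=\int S_{00}=0$. Therefore each open set $\Omega_k$ is contained in the layer $h_{k-1}<z<h_k$. As these sets cover $D$ up to a negligible set, the theorem follows. \qed
\end{proof}

We now return to the classical problem.

\begin{corollary}\label{cor:surface}
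Let $d\geq1$, $h\in(0,\infty]$, $c\in\R$ and $g>0$. Let $\Omega$ have a locally Lipschitz boundary, and let $\phi\in C^2(\Omega)\cap C^1(\overline\Omega)$ satisfy \eqref{ww}, the boundary conditions holding almost everywhere. If the wave is fully localized, then $\phi$ is constant and $\Omega=\{-h<z<0\}$.
\end{corollary}
\begin{proof}
We take $N=2$, $(\rho_1,\rho_2)=(1,0)$, $(h_0,h_1,h_2)=(-h,0,+\infty)$, $B_1=B_2=0$, $\Omega_1=\Omega$ and $\Omega_2=D\setminus\overline\Omega$. Assumptions (\textbf{A1}) and (\textbf{A2}) hold by definition of a fully localized wave. Assumption (\textbf{A3}) follows from \eqref{ww1} and the divergence theorem, first for smooth $\psi$, and then by density.

Let $\ee_i$ be the $i$-th horizontal unit vector. The field $\partial_i\phi\,(\nabla\phi-c\ee)+p\,\ee_i$ is continuous in $\overline\Omega$ and divergence free in $\Omega$. By \eqref{ww1}, its normal component on $\partial\Omega$ is $p\,\nu_i$. This vanishes on $\Gamma$ by \eqref{ww2}, and on the bottom because $\nu$ is vertical there. Since $p=0$ in $\Omega_2$, we obtain (\textbf{A4}). Theorem \ref{th:layers} applies, and a Lipschitz domain which agrees with $\{-h<z<0\}$ up to a negligible set is equal to it. \qed
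\end{proof}

\begin{remark}
The planar solitary waves of \cite{FH,AT} show that Corollary \ref{cor:surface} fails for $d=0$. Extended independently of $y$, they also show that localization in the direction of propagation is not enough. Nor can irrotationality simply be dropped: a compactly supported steady flow of Gavrilov \cite{Gav}, placed under a flat surface, is a nontrivial solution of the Euler equations with $c=0$.
\end{remark}

\subsection{The effect of surface tension}

Let $\sigma>0$ and $\Omega=\{-h<z<\eta(X)\}$. We replace \eqref{ww2} by
\begin{equation}\label{cap}
\tfrac12|\nabla\phi|^2-c\phi_x+g\eta=\sigma\dv\frac{\nabla\eta}{A}\ \text{ on }\Gamma,\qquad A=\sqrt{1+|\nabla\eta|^2}.
\end{equation}
The next result shows how the waves of \cite{GS,BGSW,BGW1,BGW2} escape the obstruction.

\begin{proposition}\label{prop:cap}
Let $d\geq1$. Let $\eta\in C^2(\R^{1+d})$, with $\eta>-h$ and $\nabla\eta\in L^2$, and let $\phi\in C^2(\Omega)\cap C^1(\overline\Omega)$. If \eqref{ww1}, \eqref{loc} and \eqref{cap} hold, then for $j=1,\dots,d$,
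\begin{equation}\label{capid}
\sigma\int\frac{\eta_x^2-\eta_{y_j}^2}{\sqrt{1+|\nabla\eta|^2}}=\int_\Omega\big(\phi_z^2+|\nabla_y\phi|^2+\phi_{y_j}^2\big).
\end{equation}
In particular, if $c\neq0$ and $\eta\not\equiv0$, then $\eta$ is not invariant under the exchange of $x$ and $y_j$, and so it is not radial.
\end{proposition}
\begin{proof}
We argue as in Corollary \ref{cor:surface} and Lemma \ref{lem:mom}. Now $p=-\sigma\dv(\nabla\eta/A)$ on $\Gamma$, so the left hand side of \eqref{mom} is equal to
$$\int_\Gamma f\,p\,\nu_i=\sigma\int f\,\partial_i\eta\,\dv\frac{\nabla\eta}A=\sigma\int\Big((A-1)\,\partial_if-\sum_{j=0}^d\frac{\partial_i\eta\,\partial_j\eta}A\,\partial_jf\Big).$$
Thus (\textbf{H1}) and (\textbf{H2}) hold once we add the integrable functions $\sigma\,\partial_i\eta\,\partial_j\eta/A$ to $S_{ij}$, and $\sigma(A-1)$ to $F_0$. Lemma \ref{lem:impulse} and its proof are unchanged. For the new $S_{ij}$, Lemma \ref{lem:long} and Theorem \ref{th:poh} (ii) give $\int(S_{00}-S_{jj})=\int q=\int_\Omega|\nabla\phi|^2$, which is \eqref{capid}.

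If $\eta$ has the stated symmetry, the left hand side of \eqref{capid} vanishes. Then $\phi$ is constant, as in the proof of Theorem \ref{th:layers}. By \eqref{ww1} we get $c\eta_x=0$, and hence $\eta\equiv0$ when $c\neq0$. \qed
\end{proof}

\subsection{Continuous stratification}

Here $d=1$, $h<\infty$, $c>0$ and $\Omega=\{-h<z<\eta(X)\}$. The velocity $\uu=(\uu_h,w)$, with $\uu_h=(u_0,u_1)$, the density $\rho$ and the pressure $p$ are of class $C^1(\overline\Omega)$. Setting $\vv=\uu-c\ee$, we consider the Euler equations
\begin{equation}\label{euler}
\rho\,(\vv\cdot\nabla)\uu+\nabla p=-\rho g\,\nabla z,\qquad\dv\uu=0\quad\text{in }\Omega .
\end{equation}
On top, either $p=0$ (free surface) or $\eta\equiv0$ (rigid lid). We assume the following.
\begin{itemize}
\item[(\textbf{B1})] There is $\zeta\in C^2(\R^2\times[-h,0])$, with $\zeta_s>0$, $\zeta(\cdot,-h)=-h$ and $\zeta(\cdot,0)=\eta$, such that on each surface $z=\zeta(X,s)$ the field $\vv$ is tangent and $\rho$ takes a constant value $\varrho(s)>0$.
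\item[(\textbf{B2})] There is no stagnation: $u_0<c$ in $\overline\Omega$.
\item[(\textbf{B3})] Let $\beta=\zeta-s$ and $p_0(s)=g\int_s^0\varrho$. As functions of $(X,s)$, the quantities $\uu$, $\beta$, $\nabla_X\beta$ and $\beta_s$ are bounded and square integrable. For each $s$, the quantities $\uu$, $\beta$ and $p-p_0(s)$ tend to $0$ as $|X|\to\infty$.
\end{itemize}
In a stably stratified fluid without overturning, the surfaces in (\textbf{B1}) are the level sets of the density.

\begin{theorem}\label{th:strat}
Under assumptions (\textbf{B1})--(\textbf{B3}), every solution of \eqref{euler} satisfies $\uu\equiv0$ and $\beta\equiv0$.
\end{theorem}
\begin{proof}
We first show that the flow is irrotational along each surface $z=\zeta(X,s)$; this is a form of Ertel's theorem. The Bernoulli function $B=p+\rho(\frac12|\uu|^2-cu_0+gz)$ is constant along the streamlines of $\vv$. Each streamline stays on one surface, where $\sup(u_0-c)<0$ by (\textbf{B2}) and (\textbf{B3}). It therefore escapes to infinity, and
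\begin{equation}\label{bern}
B=p_0(s)+g\varrho(s)s\quad\text{on }z=\zeta(X,s).
\end{equation}
If $\tau$ is tangent to this surface, \eqref{euler} and \eqref{bern} give $\rho\,(\vv\times\curl\uu)\cdot\tau=\nabla B\cdot\tau=0$. Since $\vv$ is tangent and nonzero, the normal component of $\curl\uu$ vanishes. From now on we use the variables $(X,s)$. We have just shown that there is a function $\varphi$, with $\varphi(0,s)=0$, such that
\begin{equation}\label{pot}
\uu_h+w\,\nabla_X\zeta=\nabla_X\varphi ,
\end{equation}
and $\nabla_X\varphi$ is square integrable by (\textbf{B3}). The tangency of $\vv$, and the equation $\dv\vv=0$ integrated between two surfaces, give
\begin{equation}\label{mass}
w=\uu_h\cdot\nabla_X\zeta-c\zeta_x,\qquad\dv_X\big(\zeta_s\uu_h-c\beta_s\ee\big)=0 .
\end{equation}

Next, we set
$$S_{ij}=\int_{-h}^0\varrho\,u_iu_j\,\zeta_s\,ds,\qquad G=\int_{-h}^0\varrho\,w^2\zeta_s\,ds,\qquad M_i=\int_{-h}^0\varrho\,u_i\,\zeta_s\,ds,$$
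and $K=S_{00}+S_{11}+G$. For $i=0,1$, the field $\rho u_i\vv+p\,\ee_i$ is divergence free and tangent to $\partial\Omega$. Hence \eqref{mom} holds with $\Pi=\int_{-h}^0p\,\zeta_s\,ds$ in place of $cM_0-F$. By \eqref{bern},
$$\Pi=cM_0-\tfrac12K+\int_{-h}^0(p_0-g\varrho\beta)(1+\beta_s)\,ds .$$
We have $p_0\beta_s-g\varrho\beta=(p_0\beta)_s$, and $p_0\beta$ vanishes for $s=-h$ and $s=0$. Thus $\Pi$ differs by a constant from $cM_0-F$, where
$$F=\tfrac12K+g\int_{-h}^0\varrho\,\beta\beta_s\,ds\in L^1(\R^2).$$
This proves (\textbf{H1}) and (\textbf{H2}), with $V=0$.

By \eqref{pot}, $\zeta_su_0=\varphi_x+\beta_s\varphi_x-\zeta_sw\zeta_x$. Therefore (\textbf{H3}) holds with $J=0$, $\Psi_1=0$, and
$$q=c\int_{-h}^0\varrho\,(\beta_s\varphi_x-\zeta_sw\zeta_x)\,ds,\qquad\Psi_2=c\int_{-h}^0\varrho\,\varphi\,ds .$$
For almost every $s$, the divergence free field in \eqref{mass} belongs to $L^2(\R^2)$. By Lemma \ref{lem:approx} (i), it is orthogonal to $\nabla_X\varphi(\cdot,s)$. In view of \eqref{pot} and of the first relation in \eqref{mass}, this reads
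$$c\int_{\R^2}\beta_s\varphi_x\,dX=\int_{\R^2}\zeta_s\,\uu_h\cdot(\uu_h+w\nabla_X\zeta)\,dX=\int_{\R^2}\zeta_s\big(|\uu|^2+c\,w\zeta_x\big)\,dX .$$
Multiplying by $\varrho$ and integrating in $s$, we obtain $\int q=\int K$.

Corollary \ref{cor:rigid} now gives $u_1=w=0$. The streamlines are then straight lines parallel to $\ee$. Along them $u_0$ is constant, since $\dv\uu=0$, and so $u_0=0$ by (\textbf{B3}). Finally, \eqref{mass} yields $\beta_x=0$, and thus $\beta\equiv0$. \qed
\end{proof}

\appendix
\section{Approximation by compactly supported functions}

The following standard lemma allows us to use as test functions potentials which are not known to decay.

\begin{lemma}\label{lem:approx}
Let $n\geq2$ and $H=\R^n\times(-\infty,0)$.
\begin{itemize}
\item[(i)] If $\varphi\in C^1(\R^n)$ and $\nabla\varphi\in L^2$, there are $\varphi_R\in C^1_c(\R^n)$ such that $\nabla\varphi_R\to\nabla\varphi$ in $L^2(\R^n)$ as $R\to\infty$.
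\item[(ii)] If $\phi\in C^1(\overline H)$, $\nabla\phi\in L^2(H)$ and $\nabla_X\phi(\cdot,0)\in L^2(\R^n)$, there are $\phi_R\in C_c^1(\overline H)$ such that $\nabla\phi_R\to\nabla\phi$ in $L^2(H)$ and $\nabla_X\phi_R(\cdot,0)\to\nabla_X\phi(\cdot,0)$ in $L^2(\R^n)$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Let $a_R$ be the mean of $\varphi$ over the annulus $A_R=\{R<|X|<2R\}$, which is connected. We set $\varphi_R=\chi(|X|/R)(\varphi-a_R)$. The Poincar\'e inequality gives
$$R^{-2}\int_{A_R}|\varphi-a_R|^2\leq C\int_{A_R}|\nabla\varphi|^2\to0 .$$
This controls the term containing the derivative of the cutoff, and the other term converges to $\nabla\varphi$ by dominated convergence.

(ii) Let $a_R$ be the mean of $\phi$ over $A_R^-=H\cap\{R<|(X,z)|<2R\}$, and set $\phi_R=\chi(|(X,z)|/R)(\phi-a_R)$. The convergence in $L^2(H)$ follows as in (i). On the boundary, the trace and Poincar\'e inequalities in $A_1^-$ give, after scaling,
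$$R^{-2}\int_{A_R}|\phi(X,0)-a_R|^2\,dX\leq\frac CR\int_{A_R^-}|\nabla\phi|^2\to0 ,$$
and we conclude in the same way. \qed
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} I. Arkoudis, P. Smyrnelis, Ground state of some variational problems in Hilbert spaces and applications to P.D.E., arXiv preprint (2025).

\bibitem{BL} H. Berestycki, P.-L. Lions, Nonlinear scalar field equations, I. Existence of a ground state, Arch. Ration. Mech. Anal. 82 (1983).

\bibitem{survey} S. V. Haziot, V. M. Hur, W. A. Strauss, J. F. Toland, E. Wahl\'en, S. Walsh, M. H. Wheeler, Traveling water waves -- the ebb and flow of two centuries, Quart. Appl. Math. 80 (2022).

\bibitem{FH} K. O. Friedrichs, D. H. Hyers, The existence of solitary waves, Comm. Pure Appl. Math. 7 (1954).

\bibitem{AT} C. J. Amick, J. F. Toland, On solitary water-waves of finite amplitude, Arch. Ration. Mech. Anal. 76 (1981).

\bibitem{Hur} V. M. Hur, No solitary waves exist on 2D deep water, Nonlinearity 25 (2012).

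\bibitem{IT} M. Ifrim, D. Tataru, No solitary waves in 2D gravity and capillary waves in deep water, Nonlinearity 33 (2020).

\bibitem{GS} M. D. Groves, S.-M. Sun, Fully localised solitary-wave solutions of the three-dimensional gravity-capillary water-wave problem, Arch. Ration. Mech. Anal. 188 (2008).

\bibitem{BGSW} B. Buffoni, M. D. Groves, S.-M. Sun, E. Wahl\'en, Existence and conditional energetic stability of three-dimensional fully localised solitary gravity-capillary water waves, J. Differential Equations 254 (2013).

\bibitem{BGW1} B. Buffoni, M. D. Groves, E. Wahl\'en, A variational reduction and the existence of a fully localised solitary wave for the three-dimensional water-wave problem with weak surface tension, Arch. Ration. Mech. Anal. 228 (2018).

\bibitem{BGW2} B. Buffoni, M. D. Groves, E. Wahl\'en, Fully localised three-dimensional gravity-capillary solitary waves on water of infinite depth, J. Math. Fluid Mech. 24 (2022).

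\bibitem{Craig} W. Craig, Non-existence of solitary water waves in three dimensions, Philos. Trans. Roy. Soc. London Ser. A 360 (2002).

\bibitem{Wheeler} M. H. Wheeler, Integral and asymptotic properties of solitary waves in deep water, Comm. Pure Appl. Math. 71 (2018).

\bibitem{Starr} V. P. Starr, Momentum and energy integrals for gravity waves of finite height, J. Marine Res. 6 (1947).

\bibitem{LH} M. S. Longuet-Higgins, On the mass, momentum, energy and circulation of a solitary wave, Proc. Roy. Soc. London Ser. A 337 (1974).

\bibitem{BO} T. B. Benjamin, P. J. Olver, Hamiltonian structure, symmetries and conservation laws for water waves, J. Fluid Mech. 125 (1982).

\bibitem{Gui} C. Gui, Hamiltonian identities for elliptic partial differential equations, J. Funct. Anal. 254 (2008).

\bibitem{dBS} A. de Bouard, J.-C. Saut, Solitary waves of generalized Kadomtsev--Petviashvili equations, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 14 (1997).

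\bibitem{Maris1} M. Mari\c s, Nonexistence of supersonic traveling waves for nonlinear Schr\"odinger equations with nonzero conditions at infinity, SIAM J. Math. Anal. 40 (2008).

\bibitem{BK} J. Bae, D. Kawagoe, Nonexistence of multi-dimensional solitary waves for the Euler--Poisson system, Phys. D (2024).

\bibitem{Maris2} M. Mari\c s, Traveling waves for nonlinear Schr\"odinger equations with nonzero conditions at infinity, Ann. of Math. 178 (2013).

\bibitem{BR} J. Bellazzini, D. Ruiz, Finite energy traveling waves for the Gross--Pitaevskii equation in the subsonic regime, Amer. J. Math. 145 (2023).

\bibitem{VW} E. Varvaruca, G. S. Weiss, A geometric approach to generalized Stokes conjectures, Acta Math. 206 (2011).

\bibitem{Gav} A. V. Gavrilov, A steady Euler flow with compact support, Geom. Funct. Anal. 29 (2019).

\end{thebibliography}

\end{document}
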